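\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\crk}{\operatorname{cr}}

\begin{document}

\title{First Betti numbers, injectivity radius and asphericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a closed Riemannian manifold of dimension at least 3
has bounded curvature and large injectivity radius then its first
Betti number is small in proportion to its volume.
The argument applies to every finite complex of bounded valence
which satisfies a local form of the conditions $\pi_1=1$ and $H^1_c=H^2_c=0$.
It follows that if $\pi$ is a finitely presentable sofic group with
$H^s(\pi;\Z[\pi])=0$ for $s\leq2$ then $\beta_1^{(2)}(\pi)=0$,
and every finite $PD_4$-complex with group $\pi$ and $\chi\leq0$ is aspherical.
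\end{abstract}

\maketitle

\section{Introduction}

A $PD_3$-complex whose fundamental group has one end is aspherical.
Hillman studied the indecomposable $PD_3$-complexes with virtually free group,
and asked whether every $PD_3$-complex is virtually a 3-manifold \cite{Hi12}.
One test is the growth of $\beta_1$ in residual towers of finite regular covers.
For aspherical closed 3-manifolds the growth is sublinear,
by geometrization and \cite{LL,Lu94}, while for hyperbolic surfaces it is linear.

We shall show that this difference between dimensions 2 and 3 has a
combinatorial cause, which requires neither geometrization, nor duality,
nor even a common universal cover.
Our main result, Theorem 5.2, asserts that in a finite complex of bounded valence
$\beta_1$ is a small fraction of the number of vertices, provided that loops,
1-cocycles and 2-cocycles can be trivialized locally, up to a large scale.
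In particular, {\it for each $n\geq3$ and $\varepsilon>0$ there is an $R$ such that
\[\beta_1(M)\leq\varepsilon\,\mathrm{vol}(M)\]
for every closed Riemannian $n$-manifold $M$ with sectional curvatures in $[-1,1]$
and injectivity radius at least $R$.}
No assumption is made on the sign of the curvature or on $\pi_1(M)$.

For groups we deduce that {\it if $\pi$ is finitely presentable and sofic,
and $H^s(\pi;\Z[\pi])=0$ for $s\leq2$, then $\beta_1^{(2)}(\pi)=0$.}
This covers all finitely presentable residually finite groups which have
one end and are simply connected at infinity.
Since $\pi$ need not be a duality group the result can be used to {\it prove\/}
asphericity, and we obtain a 4-dimensional analogue of our opening sentence
(Theorem 7.2).

The closest earlier result is the recent proof of the Singer conjecture for
finite aspherical $PD_4$-complexes \cite{OA}.
That theorem assumes asphericity and duality, but not soficity,
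so it neither contains ours nor follows from it.
Normalized Betti numbers of manifolds with growing injectivity radius
were determined for locally symmetric spaces in \cite{seven},
and their convergence in nonpositive curvature is the subject of \cite{ABBG}.

Our argument has two parts.
The first (Theorem 3.2) holds for every finite 2-complex:
in large pieces of a suitable nilpotent cover almost all of $\beta_1$
comes from free quotients of the fundamental group.
It may be seen as a quantitative form of Howie's criterion for largeness \cite{Ho}.
The second (Theorem 5.1) bounds the rank of such quotients.
We choose a map to a graph which nearly minimizes a combination of
length and rank. A count in the manner of Kneser shows that a typical
wall branches at only boundedly many places.
The hypothesis on 2-cocycles lets us cap off the branches,
and this either shortens the map or raises the rank cheaply.

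In the final section we mention some questions.
We do not settle the realization question of \cite{Hi12}.

\section{regular vertices}

Until \S6 all complexes are simplicial and of dimension at most 2.
We fix a bound $q$ for the valences of their vertices,
and an increasing function $\phi:\mathbb{N}\to\mathbb{N}$ with $\phi(r)\geq r$.
Let $|W|$ be the number of vertices of $W$, and let $B(v,r)$ be the full
subcomplex on the vertices at distance at most $r$ from $v$.
It has at most $(q+1)^r$ vertices.
If $c$ is a 1-cochain let $\|c\|=\sum|c(e)|$, summed over the unoriented edges.
Betti numbers are rational.
The {\it corank\/} $\crk(W)$ of a connected finite complex is the maximal rank
of a free quotient of $\pi_1(W)$; in general we sum over the components.
Thus $\crk(W)\leq\beta_1(W)\leq q|W|$.

A vertex $v$ of $W$ is {\it $R$-regular\/} if the following hold for all $r\leq R$,
with integer coefficients.
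\begin{enumerate}
\item[(R0)] Every loop in $B(v,r)$ is null-homotopic in $B(v,\phi(r))$.
\item[(R1)] Every 1-cocycle on $W$ supported in $B(v,r)$ is the coboundary
of a 0-cochain supported in $B(v,\phi(r))$.
\item[(R2)] If $c$ is a 1-cochain on $B(v,\phi(r))$ and $dc$ is supported in $B(v,r)$
then the extension of $dc$ by zero is the coboundary in $W$ of a
1-cochain supported in $B(v,\phi(r))$.
\end{enumerate}
Let $R^+=\phi(R)+1$. These conditions depend only on the rooted complex $B(v,R^+)$.
If $v$ is $R$-regular then $B(v,R)$ lifts isomorphically onto the $R$-ball about
each preimage of $v$ in any covering space, by (R0).
Hence all preimages of an $R^+$-regular vertex are $R$-regular.

\begin{lemma}
An integral $1$-cocycle $c$ with at most $L$ edges in its support is cohomologous
to one supported on those of these edges which have no $L$-regular endpoint.
\end{lemma}

\begin{proof}
The restriction of $c$ to each component of its support is a cocycle,
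since any two sides of a triangle meet.
A component containing an $L$-regular vertex $v$ lies in $B(v,L)$, and so (R1) applies.
\end{proof}

\begin{lemma}
For each $m$ there is an integer $r\geq1$ with the following property.
Let $\Sigma$ be a set of at most $m$ vertices of $W$, all $r$-regular.
Let $c$ be a $1$-cochain with values in $\{0,\pm1\}$ such that $dc$ is supported on
triangles with vertices in $\Sigma$.
Then $dc=d\kappa$ for an integral $1$-cochain $\kappa$ with $\|\kappa\|\leq r$
which is supported in $\bigcup_{v\in\Sigma}B(v,r)$.
\end{lemma}

\begin{proof}
Let $s_0=1$, $s_{i+1}=3\phi(s_i)$ and $\Sigma_0=\Sigma$.
Suppose that the balls $B(v,s_i)$ with $v\in\Sigma_i$ cover the support of $dc$.
If two points of $\Sigma_i$ are within $2\phi(s_i)$ of each other we delete one,
and obtain a set $\Sigma_{i+1}$ with the corresponding property.
Thus for some $i\leq m$ the balls $B(v,\phi(s_i))$ with $v\in\Sigma_i$ are disjoint.
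We apply (R2) in each, and add the results.
There are only finitely many possibilities for such a ball, its neighbourhood
and the restriction of $c$, and so $\|\kappa\|$ may be bounded in terms of $m$.
\end{proof}

The next lemma is the estimate behind L\"uck's Approximation Theorem \cite{Lu94};
see also \cite{El}.
Let $\Delta$ be the Laplacian on real 1-cochains, let $D=D(q)\geq2$ bound its norm,
and let
\[\tau_j(v)=\tfrac12\sum_{e\ni v}\langle(1-\Delta/D)^je,e\rangle.\]
This number lies in $[0,q]$ and depends only on $B(v,j+2)$.

\begin{lemma}
For each $\varepsilon>0$ there is a $j$ such that, for every finite $W$,
\[\beta_1(W)\leq\sum_v\tau_j(v)\leq\beta_1(W)+\varepsilon|W|.\]
\end{lemma}

\begin{proof}
The sum is the trace of $(1-\Delta/D)^j$.
The product of the nonzero eigenvalues of $\Delta$ is a positive integer,
so if $0<t<1$ at most $q|W|\log D/\log(1/t)$ of them are less than $t$.
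Choose $t$ small, and then $j$ large.
\end{proof}

\section{free quotients}

Let $\pi$ be a finitely generated group and let $G$ be its maximal residually
torsion-free nilpotent quotient.
Let $G=K_1\geq K_2\geq\dots$ be the rational lower central series, and let $Q_i=G/K_i$.
Orderings of the factors $K_i/K_{i+1}$ determine compatible bi-invariant
orderings of $G$ and the $Q_i$.
The formal series with well-ordered support form a division ring $\Q((G))$ \cite{Ne}.
Let $\mathcal{D}_i$ be the set of such series whose support meets each coset
of $K_i$ in a finite set, and let $\mathcal{D}=\bigcup\mathcal{D}_i$.
The idea of the following lemma goes back to Eizenbud and Lichtman \cite{EL}.

\begin{lemma}
Each $\mathcal{D}_i$ is a ring, which maps homomorphically to $\Q((Q_i))$,
and $\mathcal{D}$ is a division ring.
\end{lemma}

\begin{proof}
An element of $Q_i$ is a product of elements of two given well-ordered sets
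in only finitely many ways. This gives the first assertion.
Let $g$ be the least element of the support of a nonzero $u\in\mathcal{D}_i$.
Since $\bigcap K_j=1$, it is the only element of this support in $gK_j$,
for some $j\geq i$.
Then $u=cg(1-h)$, where $c\in\Q^\times$, $h\in\mathcal{D}_j$ and the support of $h$
projects to a well-ordered set $S$ of positive elements of $Q_j$.
Each element of $Q_j$ is the product of only finitely many sequences in $S$ \cite{Ne},
and so $\sum h^k\in\mathcal{D}_j$.
\end{proof}

\begin{theorem}
Let $X$ be a finite connected complex. Then there is a nilpotent regular cover $X'$
and a sequence of finite subcomplexes $W\subseteq X'$ along which
\begin{enumerate}
\item for each $r$ and each vertex $x$ of $X$, the proportion of vertices $v$ of $W$
which lie over $x$ and have $B_{X'}(v,r)\subseteq W$ tends to $1/|X|$;
\item $(\beta_1(W)-\crk(W))/|W|$ tends to $0$.
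\end{enumerate}
\end{theorem}

\begin{proof}
Let $\pi=\pi_1(X)$, let $\widehat X$ be the cover with group $G$, and let
$C_1=C_1(\widehat X;\Q)$. This is a free left $\Q[G]$-module,
with basis given by lifts of the $E$ edges of $X$.
Let $s$ be the dimension of the subspace of $\mathcal{D}\otimes C_1$ spanned by
the cycles, and let $d=E-s$.
By linear algebra over $\mathcal{D}$ there are cycles $t_1,\dots,t_s$,
edges $e_1,\dots,e_d$ and $\Q[G]$-homomorphisms
$\xi_1,\dots,\xi_s,\zeta_1,\dots,\zeta_d$ from $C_1$ to $\mathcal{D}$ such that
\[\xi_a(t_b)=\delta_{ab},\qquad\zeta_a(e_b)=\delta_{ab},\]
and the $\zeta_a$ vanish on all cycles.
Choose $i$ so that all these maps take values in $\mathcal{D}_i$,
and let $K=K_i$, $Q=Q_i$ and $X'=K\backslash\widehat X$.

The images $t_b'$ of the $t_b$ in $C_1(X';\Q)$ are independent over $\Q[Q]$,
as we see on projecting the $\xi_a$ to $\Q((Q))$.
We claim that they represent torsion elements of $H_1(X';\Q)$.
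Otherwise, since $\Q[Q]$ is an Ore domain, there is a homomorphism
$C_1(X';\Q)\to\Q[Q]$ which vanishes on boundaries but not on some $t_b'$.
This defines a homomorphism $\pi\to\Q[Q]\rtimes Q$ which does not factor through $G$.
But $\Q[Q]\rtimes Q$ is residually torsion-free nilpotent, since the powers
of the augmentation ideal of $\Q[Q]$ have trivial intersection \cite{Je}.
This proves the claim.
Hence there are $s$ 2-chains of $X'$ whose boundaries are independent over $\Q[Q]$.

Let $\Omega\subseteq X'$ be a finite subcomplex which maps onto $X$ and contains these
2-chains and the images of the $e_b$.
Let $W=P\Omega$, where $P$ runs through a sequence of finite subsets of $Q$
with $|Pg\setminus P|=o(|P|)$ for all $g\in Q$.
Then (1) is clear.
Moreover, $W$ has $E|P|+o(|P|)$ edges and its space of 1-boundaries has dimension
at least $s|P|$. Therefore
\begin{equation}\label{upper}
\beta_1(W)\leq d|P|-|W|+\beta_0(W)+o(|P|).
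\end{equation}

Let $\widehat W$ be the preimage of $W$ in $\widehat X$, and let $\mathcal{M}$ be the
right $\Q[K]$-module of $K$-maps $C_1(\widehat W;\Q)\to\Q[K]$ which vanish on cycles.
We identify $P$ with a set of coset representatives in $G$.
For $g\in P$ let $\zeta_{a,g}(e)$ be the part of the series $\zeta_a(e)g^{-1}$
supported in $K$. This is a finite sum, by the choice of $i$,
and so $\zeta_{a,g}\in\mathcal{M}$.
Since $\zeta_{a,g}(g'e_b)=\delta_{ab}\delta_{gg'}$ for $g'\in P$,
the module $\mathcal{M}$ maps onto $\Q[K]^{d|P|}$.
On applying the augmentation we see that it needs at least $d|P|$ generators.

Let $V$ be a component of $W$, and let $H\leq K$ be the image of $\pi_1(V)$.
The corresponding summand of $\mathcal{M}$ is
$\Q[K]^{|V|-1}\oplus\mathrm{Der}(H,\Q[K])$.
Since $H$ is finitely generated and torsion-free it is a free product of $k$ groups
$H_j$, each infinite cyclic or with one end, by the theorems of Grushko and Stallings.
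Each $\mathrm{Der}(H_j,\Q[K])$ is a cyclic module, for if $H_j$ has one end
then all derivations into a free $\Q[H_j]$-module are inner.
Thus this summand has $|V|-1+k$ generators.
Each $H_j$ maps onto $\Z$, since $G$ is residually torsion-free nilpotent,
and so $k\leq\crk(V)$. Hence
\[d|P|\leq|W|-\beta_0(W)+\crk(W).\]
Together with (\ref{upper}) this gives the second assertion.
\end{proof}

\section{labellings and the Dicks--Dunwoody Theorem}

Let $W$ be a finite connected complex and $F(A)$ the free group on a finite
alphabet $A$. A {\it labelling\/} $\alpha$ assigns an element of $F(A)$ to each
oriented edge, so that reversing an edge inverts its label and the product around
each triangle is 1.
There is then a map $f$ from the vertices of the universal cover $\widetilde W$ to $F(A)$
with $\alpha(u,u')=f(u)^{-1}f(u')$, which is equivariant with respect to a
{\it holonomy\/} homomorphism $\pi_1(W)\to F(A)$.
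The {\it rank\/} $n(\alpha)$ is the rank of the image of the holonomy,
and the {\it length\/} $\ell(\alpha)$ is the sum of the reduced word lengths of the labels,
over the unoriented edges.
The rank is at most the number of edges with nontrivial label,
so $n(\alpha)\leq\ell(\alpha)$.
The exponent sum of a letter $x\in A$ is a 1-cocycle $c_x$.

Let $T(v,r)$ be the subtree of the Cayley tree $T$ of $F(A)$ spanned by the image of
$B(\tilde v,r)$, where $\tilde v$ is a lift of $v$.
We say that $\alpha$ is {\it $R$-separated\/} if the holonomy is onto and,
for each $v$, the edges of $T(v,R)$ carry distinct letters.

\begin{lemma}
Let $\alpha$ be a labelling of $W$ of positive rank. For each $R$ there is
a connected cover, of some finite degree $k$, with an $R$-separated labelling
$\alpha'$ such that $n(\alpha')-1=k(n(\alpha)-1)$ and $\ell(\alpha')\leq k\ell(\alpha)$.
\end{lemma}

\begin{proof}
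The image $H$ of the holonomy is residually finite, so it has a normal subgroup $H'$
of finite index $k$ such that each $T(v,R)$ embeds in $H'\backslash T$.
The edges of the corresponding cover of $W$ map to reduced paths in this graph.
We label them by the edges outside a fixed maximal tree which these paths traverse.
The new trees are obtained from the trees $T(v,R)$ by collapsing edges.
\end{proof}

A {\it cut\/} in a connected graph is a set $U$ of vertices whose {\it size\/}
$\|d1_U\|$ is finite. Two cuts are {\it nested\/} if one of them or its complement
is contained in the other or its complement.
We shall use Theorem II.2.20 of \cite{DD}.

\smallskip
\noindent{\bf The Dicks--Dunwoody Theorem.}
{\sl If a group $H$ acts on a connected graph then there is an $H$-invariant set
$\mathcal{E}$ of pairwise nested cuts such that every cut of size $k$ is in the
Boolean algebra generated by the members of $\mathcal{E}$ of size at most $k$.}

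\begin{lemma}
Let $\gamma_1,\dots,\gamma_n$ be labellings of $W$ whose holonomies have the same kernel,
and let $t_i$ be a letter such that $t_i^{\pm1}$ occurs $k_i$ times in all in the reduced
labels of $\gamma_i$.
If the exponent sums of $t_i$ in $\gamma_i$ are independent in $H^1(W;\Q)$
then $W$ has a labelling of rank at least $n$ and length at most $\sum k_i$.
\end{lemma}

\begin{proof}
Let $\widehat W$ be the cover corresponding to the common kernel,
and $H$ its covering group, which is free.
A cut $U$ of $\widehat W$ has a class $[U]\in H^1(W;\Q)$,
obtained by summing $d1_U$ over the lifts of each edge.
The group $H$ acts freely on the Cayley tree for $\gamma_i$.
Take one edge in each orbit of $t_i$-edges, and pull back its terminal half-tree
to $\widehat W$. These cuts have total size $k_i$,
and their classes add up to the exponent sum of $t_i$.

If $U$ and $U'$ are nested then $1_U1_{U'}$ is a linear combination of
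$1$, $1_U$ and $1_{U'}$.
Hence the exponent sum of $t_i$ is a linear combination of classes of
members of $\mathcal{E}$ of size at most $k_i$.
On expanding an exterior product we find $U_i\in\mathcal{E}$, of size at most $k_i$,
with $[U_1],\dots,[U_n]$ independent.
The sets $hU_i$ and their complements are then all distinct, since $H$ is torsion-free.

For each edge $(u,u')$ of $\widehat W$ those of these sets which contain $u'$ but not $u$
form a finite chain. We list them in decreasing order, writing $x_i$ for a translate
of $U_i$ and $x_i^{-1}$ for the complement of one.
Given a triangle $u_0u_1u_2$, let $w_j$ be the word so formed from the sets which contain
$u_j$ and neither of the other vertices.
Then $(u_j,u_k)$ has label $w_j^{-1}w_k$, and so we have a labelling of $W$.
Its length is at most $\sum k_i$, and its rank is at least $n$, since $[c_{x_i}]=[U_i]$.
\end{proof}

\section{the main result}

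\begin{theorem}
For each $0<\rho\leq1$ there are $R\geq1/\rho$ and $\delta>0$ such that if $W_0$ is a finite
connected complex in which all but at most $\delta|W_0|$ vertices are $R^+$-regular then
$\crk(W_0)<1+\rho|W_0|$.
\end{theorem}

\begin{proof}
Let $a=4(q+1)$ and $m=\lceil8a/\rho\rceil$, and let $r$ be given by Lemma 2.2. Let
\[L=(m^2+2)(r+1),\qquad R=L+3r+3,\qquad b=(q+1)^R,\]
\[\delta=\frac{\rho}{8(ab+q)},\qquad K=\frac{8(ab+1)}{\rho},\qquad
\theta=\frac{\rho}{6(8bm+3)},\]
and $\Lambda=5rK+1$. We suppose that $\crk(W_0)\geq1+\rho|W_0|$.

\smallskip
\noindent{\it Step 1: an almost minimal labelling.}
Consider all labellings $\alpha$ of finite connected covers $W$ of $W_0$
with $n(\alpha)-1\geq\rho|W|$. There is at least one, by assumption. Let
\[\Psi(\alpha)=\log\frac{\ell(\alpha)}{|W|}-\Lambda\,\frac{n(\alpha)-1}{|W|}.\]
Since $n(\alpha)\leq\ell(\alpha)$ and $n(\alpha)\leq q|W|$, the infimum $\Psi_0$ of $\Psi$ is finite.
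Let $\lambda_1=\exp(\Psi_0+1+\Lambda q)$ and $\eta=\min\{1,\theta/(8rK\lambda_1)\}$,
and choose $\alpha$ with $\Psi(\alpha)<\Psi_0+\eta$.
We may assume that $\alpha$ is $R$-separated, by Lemma 4.1.

Write $N=|W|$, $n=n(\alpha)=|A|$, $\ell=\ell(\alpha)$ and $\lambda=\ell/N$.
Then $\lambda\leq\lambda_1$, the classes $[c_x]$ are independent, $\ell=\sum\|c_x\|$,
and at most $\delta N$ vertices of $W$ fail to be $R$-regular.
Since $\theta/(2\lambda_1)\geq\eta$,
\begin{equation}\label{min}
\text{no labelling of $W$ has rank $\geq n$ and length $\leq\ell-\theta N/2$.}
\end{equation}

\smallskip
\noindent{\it Step 2: a choice of letters.}
The {\it nodes\/} of the tree spanned by a set of $k$ points of $T$ are these points and
the branch points. A letter $x$ is {\it exposed\/} in this tree if it labels an edge whose
terminal vertex is a node. There are at most $2k$ nodes, so at most $4k$ letters are exposed.
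An exposed letter remains exposed if the set of points is enlarged.
Let $\Sigma_x$ be the set of vertices $v$ such that $x$ is exposed in $T(v,1)$.
Each vertex is in at most $a$ of these sets. We say that $x$ is {\it ordinary\/} if
\begin{enumerate}
\item[(i)] $|\Sigma_x|\leq m$;
\item[(ii)] $\|c_x\|>L$, and all vertices within $R$ of $\Sigma_x$ are $R$-regular;
\item[(iii)] $\|c_x\|\leq K\lambda$, and $T(v,R)$ has at most $K\lambda$ edges for $v\in\Sigma_x$.
\end{enumerate}
At most $aN/m$ letters violate (i).
By Lemma 2.1 and independence at most $q\delta N$ letters have $\|c_x\|\leq L$,
so at most $(q+ab)\delta N$ violate (ii).
The trees $T(v,R)$ have at most $b\ell$ edges altogether, since an edge of $\widetilde W$
is in at most $b$ balls of radius $R$. So at most $(1+ab)N/K$ letters violate (iii).
Each of these three bounds is at most $\rho N/8$, and so at least $\rho N/2$ letters are ordinary.

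For $x\in A$ and $y\in A^{\pm1}$ let $c_{xy}(e)$ be $1$ if the reduced word $\alpha(e)$ contains $xy$,
$-1$ if it contains $(xy)^{-1}$, and $0$ otherwise.
(These are the counting functions of Brooks \cite{Br}.)
We call $y$ the {\it successor\/} of $x$ if $\|c_{xy}\|>\frac12\|c_x\|$.
There is at most one, and it is not $x^{\pm1}$.

Draw an arrow from an ordinary letter $x$ to another, $x'$, if $x'$ is exposed in $T(v,R)$
for some $v\in\Sigma_x$, or if $x'$ or its inverse is the successor of $x$.
At most $4bm+1$ arrows leave each letter, so this graph can be coloured with $8bm+3$ colours.
Hence there is a set $J$ of at least $\theta N$ ordinary letters, with no arrows between them,
such that either all have successors in $A$, or all have successors in $A^{-1}$,
or none has a successor.

In the first two cases let $y(x)$ be the successor of $x$, and apply the automorphism of $F(A)$
which sends each $x\in J$ to $xy(x)^{-1}$ and fixes the other letters.
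Each occurrence of $x^{\pm1}$ adds one letter,
and each occurrence of $(xy(x))^{\pm1}$ then gives a cancelling pair.
These pairs are disjoint, since the successors all have the same sign.
Thus the length falls by at least $|J|$, contrary to (\ref{min}).
So no member of $J$ has a successor.

\smallskip
\noindent{\it Step 3: capping.}
Let $x\in J$. If $x$ is not exposed in the tripod spanned by the image of a triangle
then every side which crosses an $x$-edge also crosses the same following edge.
Therefore $dc_{xy}$ is supported on triangles with vertices in $\Sigma_x$.
Let $\kappa_{xy}$ be given by Lemma 2.2, with $\kappa_{xy}=0$ if $dc_{xy}=0$.
Then $\bar c_{xy}=c_{xy}-\kappa_{xy}$ is a cocycle, and
\begin{equation}\label{short}
\|\bar c_{xy}\|\leq\tfrac12\|c_x\|+r\leq\|c_x\|-1.
\end{equation}
There are at most $m^2$ edges with both ends in $\Sigma_x$.
They support $c_x-\sum_yc_{xy}$. On each edge at most one $c_{xy}$ is nonzero,
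so at most $m^2$ of the $\kappa_{xy}$ are nonzero.
Thus $c_x-\sum_y\bar c_{xy}$ is supported on at most $L$ edges, all within $r$ of $\Sigma_x$.
Hence $[c_x]=\sum_y[\bar c_{xy}]$, by (ii) and Lemma 2.1.

On expanding the exterior product of all the $[c_x]$, we find $y(x)\in A^{\pm1}$, for $x\in J$,
such that, with $\bar c_x=\bar c_{xy(x)}$, the $n$ classes
\begin{equation}\label{indep}
[\bar c_x]\quad(x\in J),\qquad[c_t]\quad(t\in A\setminus J)
\end{equation}
are independent. We call the support of $\kappa_{xy(x)}$ the {\it cap\/} of $x$.

\smallskip
\noindent{\it Step 4: a new labelling.}
We shall realize the $\bar c_x$ as exponent sums of new letters $z_x$.
Let $N_x=\bigcup_{v\in\Sigma_x}B(v,r+1)$. These subcomplexes are disjoint, for $x\in J$,
since $R\geq2r+3$ and there are no arrows in $J$.

If $w\in F(A)$ is reduced let $w^*$ be the result of inserting $z_x$ in the middle of
each subword $xy(x)$, and $z_x^{-1}$ in the middle of each $(xy(x))^{-1}$, for all $x\in J$.
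No two insertions are made at the same place.
For if $xy(x)=(x'y(x'))^{-1}$ then $c_{xy(x)}=-c_{x'y(x')}$.
This cochain is a cocycle, as $\Sigma_x\cap\Sigma_{x'}$ is empty,
and so $\bar c_x=-\bar c_{x'}$, contrary to the independence of (\ref{indep}).

Let $v\in\Sigma_x$. The tree $T(v,R)$ has exactly one $x$-edge,
and its terminal vertex $o$ is a node.
We may identify $B(v,R)$ with its lift, by (ii).
For $u\in B(v,r+1)$ let $p(u)=(o^{-1}f(u))^*$.
This does not depend on $v$, for if $v'\in\Sigma_x$ is another choice then
$B(v',r+1)\subseteq B(v,R)$.
The word $p(u)$ has at most $2K\lambda$ letters and does not involve $z_x$.
No other letter of $J$ is exposed in $T(v,R)$, so inserting the other new letters
amounts to expanding some vertices of valence 2, which are not nodes, into edges.
It follows that
\[\alpha(e)^*=p(u)^{-1}z_x^{\,c_{xy(x)}(e)}p(u')\]
for each edge $e=(u,u')$ of $N_x$. We define
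\[\gamma(e)=p(u)^{-1}z_x^{\,\bar c_x(e)}p(u')\]
for such edges, and $\gamma(e)=\alpha(e)^*$ for all edges not in any $N_x$.
Thus $\gamma(e)=\alpha(e)^*$ except on the caps.

The product around a triangle of $N_x$ is 1, since $\bar c_x$ is a cocycle.
Any other triangle has no side in a cap, and no letter of $J$ is exposed in its tripod.
The insertions then merely lengthen the legs of the tripod, and the product is again 1.
Hence $\gamma$ is a labelling. The exponent sum of $z_x$ in $\gamma$ is $\bar c_x$,
and that of $t\in A$ is $c_t$.

\smallskip
\noindent{\it Step 5: the contradiction.}
For $I\subseteq J$ let $\gamma_I$ be obtained from $\gamma$ by setting $z_x=1$ for $x\notin I$.
Thus $\gamma_\emptyset=\alpha$. Choose $I$ maximal subject to $n(\gamma_I)\geq n+|I|$.

Off the caps of members of $I$ the word $\gamma_I(e)$ is obtained from $\alpha(e)^*$
by deleting letters. For each letter $t$, old or new, let $h(t)$ be the total number of
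occurrences of $t^{\pm1}$ in $p(u)$ and $p(u')$, as $(u,u')$ runs over the at most $r|I|$
edges of these caps. Then
\[\sum_th(t)\leq4rK\lambda|I|.\]
A letter $t\in A$ occurs at most $\|c_t\|+h(t)$ times in $\gamma_I$,
and if $x\in J$ then $z_x$ occurs at most $\|\bar c_x\|+h(z_x)$ times in $\gamma_{I\cup\{x\}}$.
In particular, $\ell(\gamma_I)\leq\ell+5rK\lambda|I|$, by (iii) and (\ref{short}), and so
\[\Psi(\gamma_I)\leq\Psi(\alpha)+(5rK-\Lambda)|I|/N=\Psi(\alpha)-|I|/N.\]
Therefore $|I|<\eta N$.

If $x\in J\setminus I$ then $n(\gamma_{I\cup\{x\}})\leq n+|I|\leq n(\gamma_I)$, by maximality.
The image of the holonomy of $\gamma_{I\cup\{x\}}$ maps onto that of $\gamma_I$.
Since free groups of finite rank are hopfian, the two holonomies have the same kernel.
Hence we may apply Lemma 4.2 to the letters $t\in A\setminus J$ in $\gamma_I$ and the letters $z_x$
in $\gamma_{I\cup\{x\}}$, for $x\in J$, whose exponent sums are the classes (\ref{indep}).
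By (\ref{short}) we obtain a labelling of rank at least $n$ and length at most
\[\ell-|J|+4rK\lambda_1\eta N\leq\ell-\theta N/2.\]
This contradicts (\ref{min}).
\end{proof}

\begin{theorem}
Given $q$, $\phi$ and $\varepsilon>0$, there are $R$ and $\delta>0$ such that if $X$ is a finite
complex of valence at most $q$ in which all but at most $\delta|X|$ vertices are $R$-regular then
$\beta_1(X)\leq\varepsilon|X|$.
\end{theorem}

\begin{proof}
We may assume that $\varepsilon\leq1$. Let $R_0$ and $\delta_0<1$ be given by Theorem 5.1 for
$\rho=\varepsilon/4$, and let $R_1=R_0^+$.
A connected complex with an $R_1$-regular vertex and at most $R_1$ vertices is simply connected,
by (R0). So the complexes of Theorem 5.1 satisfy $\crk(W_0)\leq2\rho|W_0|$.
Considering each component in turn, we see that if a finite complex $W$ has $k$ vertices
which are not $R_1$-regular then
\[\crk(W)\leq\tfrac12\varepsilon|W|+qk/\delta_0.\]
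Let $j$ be given by Lemma 2.3 for $\varepsilon/4$, and let $R=\max\{R_1^+,j+2\}$.

Suppose first that $X$ is connected, and let $\sigma$ be the proportion of its vertices which
are not $R$-regular. Let $W$ run through the sequence of Theorem 3.2.
The $R$-balls about the other vertices of $X$ lift to $X'$.
Hence at most $(\sigma+o(1))|W|$ vertices of $W$ fail to be $R_1$-regular,
and the mean of $\tau_j$ over $X$ exceeds its mean over $W$ by at most $q\sigma+o(1)$. Thus
\[\frac{\beta_1(X)}{|X|}\leq\frac{\beta_1(W)}{|W|}+\frac\varepsilon4+q\sigma+o(1)
=\frac{\crk(W)}{|W|}+\frac\varepsilon4+q\sigma+o(1),\]
and so $\beta_1(X)\leq(\frac34\varepsilon+2q\sigma/\delta_0)|X|$.
This inequality is additive over components, and we may take $\delta=\varepsilon\delta_0/(8q)$.
\end{proof}

\section{manifolds and groups}

\begin{theorem}
For each $n\geq3$ and $\varepsilon>0$ there is an $R$ such that
$\beta_1(M)\leq\varepsilon\,\mathrm{vol}(M)$ for every closed Riemannian $n$-manifold $M$ with
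sectional curvatures in $[-1,1]$ and injectivity radius at least $R$.
\end{theorem}

\begin{proof}
If $R\geq1$ then $M$ has a combinatorial triangulation of valence at most $q$,
whose equilateral metric is $C$-bilipschitz to the given one,
where $q$ and $C$ depend only on $n$ \cite{BDG}.
Thus the number of vertices is at most a fixed multiple of the volume.
Let $B(v,r)$ now denote the full subcomplex of $M$.
Metric balls of radius less than $R$ are contractible.
So there is a linear function $\psi$, depending only on $n$, such that $B(v,r)$
is null-homotopic in $B(v,\psi(r))$, for $r$ in a range which grows without bound with $R$.

Let $\phi(r)=\psi(r+1)+1$, and suppose that $\phi(r)+1$ is in this range.
Then (R0) holds, and $M$ is orientable near $B(v,\phi(r))$.
For $k=1$ or $2$, a $k$-cocycle on $M$ supported in $B(v,r)$ is dual to an $(n-k)$-cycle in the
dual cell complex, lying in $B(v,r+1)$.
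Since $n-k>0$ this bounds in the union of the cells dual to the vertices of $B(v,\psi(r+1))$.
Therefore the cocycle is the coboundary of a cochain supported in $B(v,\phi(r))$.
This gives (R1). It also gives (R2), for there the extension of $dc$ by zero is a cocycle on $M$:
every 3-simplex with a face in its support lies in $B(v,r+1)$.
Now apply Theorem 5.2 to the 2-skeleton.
\end{proof}

The proof used only a bounded triangulation and local contractibility.
Hyperbolic surfaces show that (R2) cannot be omitted from Theorem 5.2,
and trivalent graphs of large girth do the same for (R1).

A finitely generated group is {\it sofic\/} if, for all $R$ and $\delta>0$, there is a finite
labelled graph in which all but a proportion $\delta$ of the $R$-balls are isomorphic
to the $R$-ball of the Cayley graph \cite{We}.
This is independent of the generating set, and passes to subgroups.
Residually finite groups and amenable groups are sofic.
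We refer to \cite{Lu} for $L^2$-Betti numbers.

\begin{theorem}
Let $\pi$ be a finitely presentable sofic group such that $H^s(\pi;\Z[\pi])=0$ for $s\leq2$.
Then $\beta_1^{(2)}(\pi)=0$.
\end{theorem}

\begin{proof}
Choose a finite generating set so large that filling in the triangles of the simplicial
Cayley graph gives a simply connected complex $Y$. Let $q$ be its valence.
The chain modules of $Y$ are finite sums of modules induced from finite subgroups,
and have no higher $\mathrm{Ext}$ into $\Z[\pi]$.
Thus the hypothesis says that each finitely supported 1-cocycle, and each finitely supported
2-cochain which vanishes on all 2-cycles, is the coboundary of a finitely supported cochain.

Fix $r$. The 2-cochains supported in $B(1,r)$ which vanish on the 2-cycles of $B(1,s)$ form a
decreasing sequence of direct summands of a finitely generated free abelian group,
and this sequence stabilizes.
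Conditions (R0), (R1) and (R2) then need only be checked on finitely many generators,
and so hold if $\phi(r)$ is large enough.
As $\pi$ is transitive on the vertices, every vertex of $Y$ is $R$-regular for all $R$.

Let $0<\varepsilon<1$, and let $j$ be as in Lemma 2.3.
Since $(1-\Delta/D)^j$ dominates the projection onto the harmonic $\ell^2$-cochains,
$\tau_j\geq\beta_1^{(2)}(\pi)$ on $Y$.
Fill in the triangles of a sufficiently good sofic approximation,
after discarding loops, repeated edges and the edges at any vertex of valence greater than $q$.
The resulting complex $X$ satisfies
\[(1-\varepsilon)\beta_1^{(2)}(\pi)|X|\leq\sum_v\tau_j(v)\leq\beta_1(X)+\varepsilon|X|\leq2\varepsilon|X|,\]
by Theorem 5.2. Now let $\varepsilon$ tend to 0.
\end{proof}

Every finitely presentable group is the fundamental group $\pi\mathcal{G}$ of a finite graph of
finitely presentable groups, with finite edge groups $G_e$ and vertex groups $G_v$ having at most
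one end. (See Theorem VI.6.3 of \cite{DD}.)

\begin{corollary}
If such a group $\pi=\pi\mathcal{G}$ is infinite and sofic, and $H^2(\pi;\Z[\pi])=0$, then
\[\beta_1^{(2)}(\pi)=\sum_e\frac1{|G_e|}-\sum_{G_v\ \mathrm{finite}}\frac1{|G_v|}.\]
\end{corollary}

\begin{proof}
The Mayer-Vietoris sequence shows that $H^2(G_v;\Z[G_v])=0$ for all $v$.
Hence the infinite vertex groups have $\beta_1^{(2)}=0$,
and the formula follows from the $L^2$-Mayer-Vietoris sequence.
\end{proof}

\section{$PD_3$-complexes and $PD_4$-complexes}

If $X$ is a connected complex with fundamental group $\pi$ then $H^2(\pi;\Z[\pi])$ is the subgroup
of $H^2(X;\Z[\pi])$ consisting of the classes which vanish on $H_2(\widetilde X;\Z)$.

\begin{corollary}
Let $X$ be a $PD_n$-complex with infinite sofic fundamental group,
and such that $H_{n-2}(\widetilde X;\Z)=0$.
Then $\beta_1^{(2)}(X)$ is given by the formula of Corollary $6.3$.
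\end{corollary}

\begin{proof}
We have $H^2(X;\Z[\pi])\cong H_{n-2}(\widetilde X;\Z)$, by Poincar\'e duality.
\end{proof}

When $n=3$ the homological condition always holds, and $\beta_2^{(2)}=\beta_1^{(2)}$.
Thus the formula of Lott and L\"uck \cite{LL} holds for all $PD_3$-complexes with sofic group,
whether or not they are virtually manifolds.

The next theorem extends the asphericity criteria of Eckmann \cite{Ec} and Hillman
(Chapter 3 of \cite{Hi}). The last step of the proof is theirs;
the new point is that no hypothesis on amenability or $L^2$-Betti numbers is needed.

\begin{theorem}
Let $X$ be a finite $PD_4$-complex whose fundamental group $\pi$ is sofic and satisfies
$H^s(\pi;\Z[\pi])=0$ for $s\leq2$. Then $\chi(X)\geq0$, and if $\chi(X)=0$ then $X$ is aspherical.
\end{theorem}

\begin{proof}
We may assume that $X$ is orientable.
Since $\pi$ is infinite, Theorem 6.2 and duality give $\beta_i^{(2)}(X)=0$ for $i\neq2$.
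Hence $\chi(X)=\beta_2^{(2)}(X)\geq0$.
If this is 0 then every finitely supported 2-cocycle on $\widetilde X$ is a limit of
$\ell^2$-coboundaries, and so vanishes on all finite cycles. Therefore
\[H_2(\widetilde X;\Z)\cong H^2(X;\Z[\pi])=H^2(\pi;\Z[\pi])=0.\]
Also $H_{4-s}(\widetilde X;\Z)\cong H^s(\pi;\Z[\pi])=0$ for $s\leq1$, and so $\widetilde X$ is contractible.
\end{proof}

The closed manifold obtained by surgery on a 2-knot in $S^4$ has $\chi=0$,
and its fundamental group is the knot group.

\begin{corollary}
The manifold obtained by surgery on a $2$-knot with sofic group $\pi$ is aspherical
if and only if $\pi$ has one end and $H^2(\pi;\Z[\pi])=0$.\qed
\end{corollary}

\section{some questions}

Can soficity be removed from Theorems 6.2 and 7.2?
We used it only to obtain finite complexes to which Theorem 5.2 applies.

Does Theorem 5.2 hold with coefficients $\mathbb{F}_p$?
Lemma 2.3 and Theorem 3.2 both depend on the characteristic being 0.

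Finally, Theorem 5.1 improves maps from a complex to a graph,
with no manifold structure on the domain.
The strategy proposed in \S9 of \cite{Hi12} asks for improvements of maps from a 3-manifold
to a $PD_3$-complex, with no manifold structure on the target.
Is there a quantity like $\Psi$ for such maps?

\begin{thebibliography}{99}

\bibitem{seven} M. Ab\'ert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault and I. Samet,
On the growth of $L^2$-invariants for sequences of lattices in Lie groups,
Ann. of Math. 185 (2017), 711--790.

\bibitem{ABBG} M. Ab\'ert, N. Bergeron, I. Biringer and T. Gelander,
Convergence of normalized Betti numbers in nonpositive curvature,
Duke Math. J. 172 (2023), 633--700.

\bibitem{BDG} J.-D. Boissonnat, R. Dyer and A. Ghosh,
Delaunay triangulation of manifolds, Found. Comput. Math. 18 (2018), 399--431.

\bibitem{Br} R. Brooks, Some remarks on bounded cohomology,
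in {\it Riemann Surfaces and Related Topics}, Ann. of Math. Studies 97 (1981), 53--63.

\bibitem{DD} W. Dicks and M. J. Dunwoody, {\it Groups Acting on Graphs},
Cambridge University Press (1989).

\bibitem{Ec} B. Eckmann, Manifolds of even dimension with amenable fundamental group,
Comment. Math. Helv. 69 (1994), 501--511.

\bibitem{EL} A. Eizenbud and A. I. Lichtman,
On embedding of group rings of residually torsion free nilpotent groups into skew fields,
Trans. Amer. Math. Soc. 299 (1987), 373--386.

\bibitem{El} G. Elek, Betti numbers are testable,
in {\it Fete of Combinatorics and Computer Science}, Bolyai Soc. Math. Stud. 20 (2010), 139--149.

\bibitem{Hi} J. A. Hillman, {\it Four-Manifolds, Geometries and Knots},
Geometry and Topology Monographs 5 (2002).

\bibitem{Hi12} J. A. Hillman, Indecomposable $PD_3$-complexes,
Algebr. Geom. Topol. 12 (2012), 131--153.

\bibitem{Ho} J. Howie, Free subgroups in groups of small deficiency,
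J. Group Theory 1 (1998), 95--112.

\bibitem{Je} S. A. Jennings, The group ring of a class of infinite nilpotent groups,
Canad. J. Math. 7 (1955), 169--187.

\bibitem{LL} J. Lott and W. L\"uck, $L^2$-topological invariants of 3-manifolds,
Invent. Math. 120 (1995), 15--60.

\bibitem{Lu94} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues,
Geom. Funct. Anal. 4 (1994), 455--481.

\bibitem{Lu} W. L\"uck, {\it $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory},
Springer (2002).

\bibitem{Ne} B. H. Neumann, On ordered division rings,
Trans. Amer. Math. Soc. 66 (1949), 202--252.

\bibitem{OA} OpenAI, The Singer conjecture in dimension four,
preprint (2026), github.com/openai/math.

\bibitem{We} B. Weiss, Sofic groups and dynamical systems,
Sankhy\=a Ser. A 62 (2000), 350--359.

\end{thebibliography}

\end{document}
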